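\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand\R{{\mathbb R}}
\newcommand\dd{\partial}
\newcommand\cA{{\mathcal A}}
\newcommand\cC{{\mathcal C}}
\newcommand\cD{{\mathcal D}}
\newcommand\cE{{\mathcal E}}
\newcommand\cF{{\mathcal F}}
\newcommand\cH{{\mathcal H}}
\newcommand\cP{{\mathcal P}}
\newcommand\cX{{\mathcal X}}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\Ein}{Ein}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{A time-periodic relativistic star which does not radiate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A static spherical star is deformed, inside an arbitrarily small ball, into a smooth time-periodic solution of the Einstein--Euler equations which has no Killing fields. The equation of state, for instance that of an ideal gas, is given in advance, and the exterior field remains exactly Schwarzschild.
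\end{abstract}

\maketitle

\section{Introduction}

In units where $4\pi G=c=1$, a self-gravitating perfect fluid obeys the Einstein--Euler equations
\begin{equation}\label{EE}
\Ein(g)=2T,\quad T=(e+p)\,u\otimes u+pg,\quad e=\mathsf e(p,S),\quad u(S)=0.
\end{equation}
The function $\mathsf e$ is the equation of state and $S$ labels the entropy; for an ideal gas $\mathsf e=(p/S)^{1/\Gamma}+p/(\Gamma-1)$. It is an old question whether an isolated system can move periodically without being stationary. The expected answer is no, because it should lose energy to gravitational waves. After Papapetrou \cite{P} and Gibbons and Stewart \cite{GS}, it was proved that a periodic asymptotically flat spacetime is stationary near infinity, in \cite{BST} for analytic metrics and by Alexakis and Schlue \cite{AS} for smooth ones. These theorems do not reach the region occupied by the matter.

The known examples do not answer the question for \eqref{EE}. A boson star has a periodic matter field but a static metric \cite{BW}. The oscillating balls of Bonnor and Faulkes \cite{BF} are spherically symmetric, and their pressure is computed from the motion instead of a given equation of state. For a given one, Makino \cite{M} found spherical solutions which follow a linear oscillation for a finite time. Bonnor \cite{B} observed that certain dust balls without symmetry do not radiate, but they are not periodic. We show that periodic solutions exist, that they need no symmetry, and that they occur next to static ones.

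By a \emph{static star} we mean a solution of \eqref{EE} on $\R\times\R^3$, with the fluid at rest and $g_0=-N_0^2(|x|)dt^2+A_0^2(|x|)|dx|^2$, which is Schwarzschild outside a ball. We assume that it is analytic near $x=0$, that $e+p$ and $e+3p$ are positive there, and that $\mathsf e$ is analytic with $\dd_S\mathsf e\ne0$ near the central state.

\begin{theorem}
For every static star and every small $\varepsilon>0$ there is $c>0$ with the following property. If $k\ge1$, $0<\omega_1<c$ and $0<\omega_{j+1}<c\,\omega_j$ for $j<k$, then \eqref{EE} has a solution on $\R\times\R^3$, with the same equation of state, such that
\begin{enumerate}
\item it coincides with the star for $|x|\ge\varepsilon$, and $e$, $p$ and the coefficients of $g$ differ everywhere from those of the star by less than $\varepsilon$;
\item for $|x|<2\varepsilon$ all its components are smooth functions of $x$ and of the angles $\omega_1t,\dots,\omega_kt\in\R/2\pi\mathbb Z$;
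\item for $k=1$ its only Killing fields are the multiples of the helical field $\dd_t+\omega_1\dd_\varphi$, and for $k\ge2$ it has no nonzero Killing field.
\end{enumerate}
In particular, it is not stationary, and it is periodic in time if the $\omega_j$ are commensurable.
\end{theorem}

The starting point is Gavrilov's steady Euler flow with compact support \cite{G}. His idea is that when the pressure is constant along streamlines, the isobaric sheets move independently, so the flow can be modulated and cut off. We use this in general relativity to build a spherical shell of moving fluid which leaves the star unchanged on both sides, except that the inner part slowly turns with respect to the outer one. We call such a shell a \emph{bearing}. Nested bearings with different axes move like gimbals. For the incompressible Euler equation, the device of carrying compactly supported solutions by rigid motions is due to \cite{CF} and \cite{EPT}.

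\section{Some auxiliary equations}

This section collects the equations and the local solutions from which a bearing is assembled.

\subsection{Field equations}

We use cylindrical coordinates $(\varpi,\varphi,z)$ and put $Z=z+i\varpi=re^{i\theta}$. The unknown functions are even in $\varpi$ and in $z$, and $\nabla$ is the Euclidean gradient in these variables. The operator
$$\Delta_d=\dd_\varpi^2+\frac{d-2}{\varpi}\dd_\varpi+\dd_z^2$$
is the Laplacian on axisymmetric functions in $\R^d$, so the usual elliptic theory applies to it. Consider a metric
$$g=-N^2(\vartheta^t)^2+X(\vartheta^\varphi-\omega\vartheta^t)^2+\gamma,\qquad \gamma=A^2(d\varpi^2+dz^2),$$
$$N=e^\nu,\quad W=\varpi b,\quad X=W^2/N^2,\quad A=e^{\zeta-\nu},$$
where $\vartheta^t=dt+\cA^t$, $\vartheta^\varphi=d\varphi+\cA^\varphi$, and $\cA^t,\cA^\varphi$ are 1-forms in $(\varpi,z)$. Let $*$ be the Hodge star of $\gamma$, and let $\cF$ be the vector field with components $\cF^I=*d\cA^I$, $I\in\{t,\varphi\}$. Indices $0,\dots,3$ refer to an orthonormal frame with $e_0=N^{-1}(\dd_t+\omega\dd_\varphi)$ and $e_3=X^{-1/2}\dd_\varphi$. Put
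$$\bar T=T-\tfrac14\cF\otimes\cF-\tfrac18g(\cF,\cF)(g-2\gamma).$$
By the standard reduction with two commuting Killing fields (\cite{Ge}; see \cite{Go} for these variables when $\cF=0$), the equation $\Ein=2T$ splits into three groups. The components along the orbits and the trace across them give
\begin{equation}\label{red}
\begin{aligned}
\Delta_3\nu+\nabla\nu\cdot\nabla\ln b&=A^2(\bar T_{00}+\bar T_{11}+\bar T_{22}+\bar T_{33})+\tfrac{X}{2N^2}|\nabla\omega|^2,\\
\Delta_5\omega+\nabla\omega\cdot\nabla(3\ln b-4\nu)&=4NA^2X^{-1/2}\,\bar T_{03},\\
\Delta_4b&=2A^2b\,(\bar T_{11}+\bar T_{22}),\\
\Delta_2\zeta+|\nabla\nu|^2&=2A^2\bar T_{33}+\tfrac{3X}{4N^2}|\nabla\omega|^2.
\end{aligned}
\end{equation}
The mixed components give, on vectors orthogonal to the orbits,
\begin{equation}\label{mix}
-*d(W\cF_I)=4W\,T(\dd_I,\cdot).
\end{equation}
The remaining trace-free part is $\cH=0$, where
$$\cH=W(\Ein-2T)_{ZZ}=2W_Z\zeta_Z-W_{ZZ}-2W\nu_Z^2+\frac{WX}{2N^2}\omega_Z^2-2WT_{ZZ}.$$
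Near the axis we shall always have $\cF=0$ and $T_{ZZ}=0$.

\begin{lemma}\label{con}
If smooth data satisfy \eqref{red}, \eqref{mix} and $\ddiv_gT=0$, then $\cH$ is holomorphic in $Z$. If $\cH=0$, then $\zeta-\ln b$ is locally constant on the axis.
\end{lemma}

\begin{proof}
The tensor $E=\Ein-2T$ is trace-free and orthogonal to the orbits, so the Bianchi identity reads $\ddiv_\gamma(WE)=0$. This is the Cauchy--Riemann equation for $\cH$. On the axis $\cH=-\frac i2b\,\dd_z(\zeta-\ln b)$.
\end{proof}

If $\zeta=\ln b$ on the axis, then $X/\varpi^2-A^2$ is $\varpi^2$ times a smooth even function, and $g$ is smooth across the axis.

\subsection{Circular flows}

Normalise the star by $N_0(0)=A_0(0)=1$, and choose the unit of length so that $e+3p=3$ at the centre. Let $p_0$ and $\rho_0$ be the central values of $p$ and of $\rho=e+p$. We magnify all lengths and times by the factor $\tau^{-2}$, where $\tau$ is small. This replaces $T$ by $\tau^4T$ in the field equations. Write
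$$\nu=\tau^4\Phi,\quad \Phi=\tfrac12r^2+\tau^2V,\quad \omega=\tau^7a,\quad b=1+\tau^2\beta,\quad \zeta=\tau^2\xi,$$
$$\rho=\rho_0+\tau^2\rho_1,\quad p=p_0+\tau^4\Pi,\quad \Pi=-\rho_0\Phi+\tau^2q,$$
and $U=(V,a,\beta,\xi)$. For the star itself $a=0$, and $U,\rho_1,q$ are $O(\tau^2)$ on bounded complex sets. Its pressure is $\Pi=\cP^0_\tau(\Phi)$, with an analytic function $\cP^0_\tau(s)=-\rho_0s+O(\tau^4)$.

A flow is \emph{circular} if $\cF=0$ and $u$ is parallel to $\dd_t+(\omega+\tau^3w)\dd_\varphi$ for some function $w$. Then $u(p)=0$, which is Gavrilov's condition. Also $u(e)=0$, so the last two equations of \eqref{EE} merely define $S$. The equation $\ddiv_gT=0$ becomes
\begin{equation}\label{eul}
d\Pi=-\rho\,\alpha,\qquad \alpha=\frac{N^2d\Phi-\frac12\tau^2w^2dX+\tau^6Xw\,da}{N^2-\tau^6Xw^2},
\end{equation}
because $\tau^4\alpha$ is the acceleration. The system \eqref{red} becomes
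\begin{equation}\label{sys}
\begin{aligned}
\Delta_3V+r\dd_r\beta-6\xi&=\rho_1+\tau^2R_1, &\qquad \Delta_4\beta&=\tau^2R_3,\\
\Delta_5a&=-4\rho_0w+\tau^2R_2, & \Delta_2\xi&=\tau^2R_4.
\end{aligned}
\end{equation}
Here the $R_i$ are analytic functions of $\tau,\varpi^2,z^2,U,\rho_1,w,\Pi$ and of the scalar products of the gradients of $r^2,V,a,\beta$. They do not contain $\nabla\xi$. A \emph{circular solution} is a smooth solution of \eqref{eul}, \eqref{sys} with $\cH=0$, and with $\zeta=\ln b$ on the axis.

We solve \eqref{eul} in two ways. The first is the modulation. Given functions $\Omega$ and $\cP$ of one variable, define $s$ and $w$ implicitly by
$$e^{2\tau^4s}=N^2-\tau^6Xw^2,\qquad w=\Omega(s)-\tau^4a.$$
Differentiation gives $\alpha=(1+\tau^2e^{-2\tau^4s}Xw\,\Omega'(s))\,ds$. So, in any metric, \eqref{eul} holds with
\begin{equation}\label{mod}
\Pi=\cP(s),\qquad \rho=-\frac{\cP'(s)}{1+\tau^2e^{-2\tau^4s}Xw\,\Omega'(s)}.
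\end{equation}
Each isobaric sheet rotates rigidly at its own rate, and $\Omega$ may be cut off. If $\Omega(r^2/2)=w_0(r)$ and $\cP(r^2/2)=-\rho_0r^2/2+\tau^2g_*(r)+O(\tau^4)$, then at $\tau=0$ we have $w=w_0$ and $q=q_0+g_*$, where
$$q_0=\tfrac12\rho_0w_0^2\varpi^2.$$

The second way is to prescribe $q$. Divide the two components of \eqref{eul} by $\tau^2z$ and $\tau^2\varpi$. We obtain two equations for $\rho_1$ and $w$ whose coefficients are analytic in $\tau,\varpi^2,z^2,U$ and in the derivatives $z^{-1}\dd_z$, $\varpi^{-1}\dd_\varpi$ of $V,a,\beta,q$. At $\tau=0$ they are
\begin{equation}\label{pre}
\rho_1=-\frac{q_z}{z},\qquad \rho_0w^2=\frac{q_\varpi}{\varpi}-\frac{q_z}{z}.
\end{equation}
Hence they determine $\rho_1$ and $w$ near any solution of \eqref{pre} with $w\ne0$.

We shall use one rotation profile throughout:
$$\bar w(r)=(r_*-r)\exp\Big(-\frac1{(r-1)(3-r)}\Big)\quad(1<r<3),\qquad \bar w=0\text{ elsewhere}.$$
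The constant $r_*\in(2,3)$ is fixed by $\int\bar w\,r^4dr=0$. Then $\bar w(2)>0$, and $\int\bar w\,r\,dr=\int\bar w\,r^4(r^{-3}-r_*^{-3})\,dr>0$.

In Lemmas \ref{start}--\ref{hopf} we take $w_0(r)=\Lambda\bar w(r/\lambda)$ with fixed $\lambda,\Lambda>0$. We also use the complex domain
$$\cD_\lambda=\{(r,\theta):\ |\ln(r/2\lambda)|<4\sigma,\ |\im\theta|<4\sigma\},$$
where $\sigma$ is a small absolute constant. We say that a sequence of circular solutions with $\tau\to0$ \emph{tends to $(V,a)$ on $\cD_\lambda$} if $U,q,w$ are holomorphic there and converge uniformly to $(V,a,0,0),q_0,w_0$. The limit satisfies
\begin{equation}\label{lim}
\Delta_3V=-z^{-1}\dd_zq_0,\qquad \Delta_5a=-4\rho_0w_0.
\end{equation}

\subsection{Cauchy problems}

We solve \eqref{sys} in the radial direction, in shrinking complex strips as in Ovsyannikov's method. For $H=\sum H_me^{im\theta}$ put
$$\|H\|_{j,\varsigma}=\sum(1+|m|)^je^{\varsigma|m|}|H_m|.$$
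Let $x$ be $\ln r$ up to an additive constant. It will range over a segment, or a complex sector, issuing from a point $x_0$. Let $\varsigma(x)=\varsigma(x_0)-|x-x_0|\ge\sigma$. The space $\cX^0$ consists of the functions with $\sup_x\|H(x)\|_{0,\varsigma(x)}<\infty$ whose coefficients are continuous in $x$, and holomorphic inside the sector. The space $\cX^1$ is defined by $H,H_x,H_\theta\in\cX^0$. Both are Banach algebras.

Since $\sin2m\theta/\sin2\theta=\sum_{j=0}^{m-1}e^{2i(m-1-2j)\theta}$, division of odd $\pi$-periodic functions by $\sin2\theta$ is bounded in these norms. Therefore
$$\varpi^{-1}\dd_\varpi=r^{-2}(\dd_x+\cot\theta\,\dd_\theta),\qquad z^{-1}\dd_z=r^{-2}(\dd_x-\tan\theta\,\dd_\theta)$$
are bounded from $\cX^1$ to $\cX^0$ on functions with our symmetry.

Keep only $\dd_x^2+\dd_\theta^2$ on the left of \eqref{sys}. The growth of the kernels $\cosh m(x-x')$ and $\sinh m(x-x')$ is compensated by the decrease of $\varsigma$. So Duhamel's formula turns the Cauchy problem at $x_0$ into an integral equation in $(\cX^1)^3\times\cX^0$. The data $(H,H_x)$ are measured in $\|\cdot\|_{1,\varsigma(x_0)}\times\|\cdot\|_{0,\varsigma(x_0)}$ for $V,a,\beta$, and with both indices $j$ lowered by one for $\xi$. At $\tau=0$, in both of our ways of solving \eqref{eul}, the functions $\rho_1,w$ do not depend on $U$, and the equation is a linear Volterra equation. If $\rho_1,w,\Pi\in\cX^0$ are analytic in $U$, $\tau$ and other parameters, the implicit function theorem therefore gives a solution for small $\tau$, analytic in the data and the parameters.

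\begin{lemma}\label{start}
For small $\tau$ there is a circular solution in $r<5\lambda/2$ which is the star for $r\le\lambda$, and another in $r>3\lambda/2$ which is the star for $r\ge3\lambda$. They tend on $\cD_\lambda$ to the solutions of \eqref{lim} which vanish for $r\le\lambda$ and for $r\ge3\lambda$ respectively.
\end{lemma}

\begin{proof}
The two cases are alike, and we treat the first. Let $r=\lambda e^x$, $|\arg x|\le\pi/8$, $|x|\le\ln\frac52$ and $\varsigma(0)=2$. Take the Cauchy data of the star at $x=0$; there $a=0$ and $\Phi$ is a constant $s_0$. Use \eqref{mod} with $\cP=\cP_\tau^0$ and $\Omega(s)=w_0\big(\sqrt{\lambda^2+2(s-s_0)}\big)$.

For $U$ with these data, $(\Phi-s_0)/x$ and $a/x$ belong to $\cX^0$, being averages of $x$-derivatives. Write $s=s_0+x\Sigma$. The functions $\Omega(s_0+x\Sigma)/x$ and $\Omega'(s_0+x\Sigma)$ are holomorphic for $\Sigma$ in a disc of fixed radius about $(r^2-\lambda^2)/2x$, and are uniformly $O(|x|^j)$ there for every $j$. The equation for $s$ has the form $\Sigma=(\Phi-s_0)/x+O(\tau^2)$. Thus $\Sigma,w,\rho_1,\Pi\in\cX^0$ are analytic in $U$ and $\tau$, and the Cauchy problem has a solution with the stated limit.

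The star solves the same system with $\Omega=0$. By Gronwall's inequality the two solutions differ by $O(|x|^j)$ for every $j$, and by Cauchy's estimates so do their derivatives for real $x$. Hence they join smoothly. Lemma \ref{con} now gives $\cH=0$ and the condition on the axis.
\end{proof}

The next lemma exploits the freedom in $q$, in the spirit of Corvino's gluing of initial data \cite{C}.

\begin{lemma}\label{glue}
There is $\eta>0$, independent of $\lambda$ and $\Lambda$, with the following property. Let two sequences of circular solutions, with the same $\tau\to0$, tend on $\cD_\lambda$ to $(V^-,a)$ and $(V^+,a)$, where $|V^--V^+|\le\eta\Lambda^2\lambda^2$. Then for small $\tau$ there is a circular solution in the annulus $|\ln(r/2\lambda)|\le\sigma$ which coincides with the first near the inner boundary and with the second near the outer one, up to conformal changes of $Z$ tending to the identity. Its $U,q,\rho_1,w$ stay bounded.
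\end{lemma}

\begin{proof}
Put $x=\ln(r/2\lambda)$. We solve Cauchy problems from $x=\pm\sigma$ to $x=0$, with $\varsigma(x)=\sigma+|x|$, and remove the jump at $x=0$ by means of two sets of parameters.

The first set is a real sequence $f=(f_m)$, $m\in2\mathbb Z$, with $\sum(1+|m|)e^{\sigma|m|}|f_m|<\infty$. Pull the given solutions back by the maps $Z\mapsto\tilde Z=Z\exp(\tau^2f^\mp)$, where
$$f^-=\sum_{m\ge0}f_me^{m(x+i\theta)}\quad(x\le0),\qquad f^+=\sum_{m<0}f_me^{m(x+i\theta)}\quad(x\ge0).$$
The functions $\nu,\omega,W,q$ transform as scalars, and $\zeta$ acquires the harmonic term $\ln|d\tilde Z/dZ|$. Taylor expansion on $\cD_\lambda$ shows that the new $U^\mp\in(\cX^1)^3\times\cX^0$, their Cauchy data, and the new $q^\mp\in\cX^1$ are analytic in $f$, in $\tau$ and in the given holomorphic functions.

The second set is a function $q^c\in\cX^1$ supported in $\sigma/4\le|x|\le3\sigma/4$. We take the Cauchy data of $U^\mp$ and prescribe
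$$q=q_0+\chi_-(q^--q_0)+\chi_+(q^+-q_0)+q^c,$$
where the cutoff $\chi_\mp(x)$ equals $1$ near $\mp\sigma$ and vanishes for $\mp x\le3\sigma/4$. For small $q^c$ and $\tau$, the implicit function theorem in the algebra $\cX^0$ gives $\rho_1$ and $w$. So both Cauchy problems are solvable. Let $J$ be the jump of the Cauchy data of $(V,a,\beta)$ at $x=0$, measured in $\|\cdot\|_{1,\sigma}\times\|\cdot\|_{0,\sigma}$.

\emph{The case $\tau=0$, $f=0$.} Here $\beta=\xi=0$, and the jump of $(V,a)$ is the sum of the Cauchy data of $(V^--V^+,0)$ and an analytic function $J_0(q^c)$ which depends only on $w_0$. This problem is invariant under scaling, so we may take $\Lambda=1$, $2\lambda=1$. We shall choose the space of controls $q^c$ so that $dJ_0(0)$ is an isomorphism.

The zonal harmonics $C_\ell$ in $\R^3,\R^4,\R^5$ are $P_\ell$, $\sin(\ell+1)\theta/\sin\theta$ and $P'_{\ell+1}$, where $P_\ell=P_\ell(\cos\theta)$ are the Legendre polynomials. We have
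\begin{equation}\label{geg}
\|C_\ell\|_{j,\sigma}\asymp(1+\ell)^{j+d/2-2}e^{\sigma\ell},\qquad \Big\|\sum c_\ell C_\ell\Big\|_{j,\sigma}\asymp\sum|c_\ell|\,\|C_\ell\|_{j,\sigma}
\end{equation}
for $j=0,1$. Indeed, expand $C_\ell$ in cosines, or $\cos\ell\theta$ in zonal harmonics, by \cite[18.5.11, 18.18.16]{DL}. In either case the norm of the term of degree $\ell-2i$ is at most $C(1+i)e^{-2\sigma i}$ times that of the leading term.

Suppose that $\Delta_d(v(r)C_\ell)=h(r)C_\ell$ on each half of the annulus, with zero data at both ends. By Green's formula the jumps (left minus right) satisfy
$$[v']-\ell[v]=\int r^{\ell+d-1}h\,dr,\qquad [v']+(\ell+d-2)[v]=\int r^{1-\ell}h\,dr.$$
These two \emph{moments} are equivalent to $((1+\ell)[v],[v'])$, uniformly in $\ell$.

For odd $m$ put $Q_m=(mP_{m+1}+(m+1)P_{m-1})/(2m+1)$, so that $Q_m'=\cos\theta\,P_m'$. For $q^c=g(r)Q_m$, the linearisation of \eqref{sys}, \eqref{pre} is
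$$\Delta_3\dot V=-\frac{m\,(rg'-(m+1)g)P_{m+1}+(m+1)(rg'+mg)P_{m-1}}{(2m+1)\,r^2},\qquad \Delta_5\dot a=\frac{2gP_m'}{r^2w_0}.$$
Integration by parts gives the moments
$$
\begin{array}{lcc}
V,\ \ell=m+1: & \frac{m(2m+3)}{2m+1}\int r^{m+1}g, & 0;\\[4pt]
V,\ \ell=m-1: & 0, & -\frac{(m+1)(2m-1)}{2m+1}\int r^{-m}g;\\[4pt]
a,\ \ell=m-1: & 2\int r^{m+1}g/w_0, & 2\int r^{-m}g/w_0.
\end{array}
$$
Every moment of even degree is controlled by exactly one $m$, except the first moment of $V$ with $\ell=0$. A radial $q^c=g_0(r)$ changes this moment by $\int g_0$ and changes no other.

The function $w_0$ is analytic and not rational, so the four integrals in the table are independent functionals of $g$. They have a dual basis $g_{m,1},\dots,g_{m,4}$ of smooth functions with the required support and
$$|g_{m,i}|+m^{-1}|g_{m,i}'|\le Ce^{-m|x|}.$$
To see the uniformity, take on each side $\pm x>0$ two test functions $h_{\pm,1},h_{\pm,2}$ dual to $1$ and $1/w_0$. The matrix of the four functionals on $r^{-m-1}h_{+,i}$ and $r^mh_{-,i}$ tends to the identity as $m\to\infty$. We use these functions for all large $m$.

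Fix $g_0$ with $\int g_0=1$, and restrict the controls to
$$q^c=c_0g_0+\sum c_{m,i}\,g_{m,i}Q_m,\qquad |c_0|+\sum m^{1/2}e^{\sigma m}|c_{m,i}|<\infty.$$
They are smooth, their norm dominates that of $\cX^1$, and by \eqref{geg} $dJ_0(0)$ is an isomorphism on this space. If $\eta$ is small, the inverse function theorem gives a small control which removes the jump, and at which $dJ_0$ is still invertible.

\emph{The general case.} At $\tau=0$ the function $\beta$ does not depend on $q^c$, and the coefficient $f_m$ contributes to it $f_me^{mx}\sin(m+1)\theta/\sin\theta$. These are all the growing harmonics of $\R^4$ of even degree on the left, and all the decaying ones on the right. By \eqref{geg}, the map from $f$ to the jump of $\beta$ is an isomorphism. The differential of $J$ in $(q^c,f)$ is thus block triangular and invertible, and $J=0$ can be solved for small $\tau$.

Near each end the solution coincides with the given one, by uniqueness for the Volterra equation. By Lemma \ref{con}, on both halves $\cH=0$, and $\zeta=\ln b$ on the axis. On the circle $x=0$, the equation $\cH=0$ and the third equation of \eqref{red} express $\nabla\zeta$ as a smooth function of $\theta$ and $\zeta$, the same for both halves. The two values of $\zeta$ agree at $\theta=0$, so by uniqueness for an ordinary differential equation $\xi$ and $\xi_x$ have no jump either. The system \eqref{sys} then gives continuity of all higher derivatives.
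\end{proof}

\subsection{Elliptic equations}

To apply Lemma \ref{glue} to a solution of a boundary value problem we need uniform analyticity. We obtain it by E.~Hopf's method \cite{H}.

\begin{lemma}\label{hopf}
Consider circular solutions in $\lambda<r<3\lambda$ given by \eqref{mod}, with $\Omega(r^2/2)=w_0(r)$ and with $\cP(s)=-\rho_0s+O(\tau^4)$ holomorphic on any bounded complex set for small $\tau$. If $U\to(V,a,0,0)$ in $C^1$ as $\tau\to0$, then they tend to $(V,a)$ on $\cD_\lambda$.
\end{lemma}

\begin{proof}
For a ball $B\subset\R^d$ let $\hat B=\{y+iy':y\in B,\ |y'|<\frac14\operatorname{dist}(y,\dd B)\}$. A harmonic function with bounded gradient in $B$ extends to $\hat B$ with comparable bounds. If $H$ is bounded and holomorphic in $\hat B$, then so are its Newton potential over $B$ and the gradient of this potential, with a bound which tends to zero with the radius. (To evaluate them at $y+iy'$, move the point of integration $v$ to $v+iy'(1-|v-y|/\operatorname{dist}(y,\dd B))_+$. The kernel keeps its order of magnitude.)

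Let $B$ be centred on the axis. If $y,y'\in\R^{d-1}$ and $(y+iy')^2=(\varpi_1+i\varpi_2)^2$, then $|\varpi_1|\le|y|$ and $|\varpi_2|\le|y'|$. Hence an even holomorphic function on the two-dimensional $\hat B$ lifts to every dimension with the same bound, and each equation of \eqref{sys} may be treated in its own dimension. In a disc away from the axis we use $d=2$ and treat $\varpi^{-1}\dd_\varpi$ as a lower order term.

Cover the circle $r=2\lambda$ by such discs, with radii equal to small absolute multiples of $\lambda$. In each of them $U$ is a harmonic function plus the potential of the remaining terms of \eqref{sys}. At $\tau=0$ the system is linear and triangular. So for small $\tau$ this integral equation is a contraction on a large ball, in a suitably weighted $C^1$ norm, both on $B$ and on $\hat B$. Thus $U$ extends to $\hat B$ with uniform bounds, and Vitali's theorem applies.
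\end{proof}

Finally, we need a planar vortex which survives perturbations. We follow the approach of Enciso and Fern\'andez \cite{EF}, who use a non-Lipschitz equation and the Leray--Schauder degree. The function $\psi_0(y)=\exp(-1/(1-|y|^2))$, extended by zero to $y\in\R^2$, satisfies $\Delta\psi_0=F(\psi_0)$ with
$$F(t)=4t(l^4-3l^3+l^2),\qquad l=\ln(1/|t|).$$
Note that $F'(t)\to+\infty$ as $t\to0$. Fix $t_1\in(0,1/e)$ with $F'>0$ on $(0,t_1)$, and a nonzero $\kappa\in C_0^\infty(0,t_1)$, $\kappa\ge0$. In the disc $B_2=\{|y|<2\}$ consider the problem
\begin{equation}\label{pla}
\Delta\psi=F(\psi)+(\mu_0+\mu_1y_1)\kappa(\psi),\qquad \psi(0)-\psi_0(0)=\dd_1\psi(0)=0.
\end{equation}
The unknowns are $\mu\in\R^2$ and $\psi\in C^{1,1/2}(\bar B_2)$, even in $y_2$ and zero on the boundary. The solutions are the fixed points of a compact map: apply $\Delta^{-1}$ to the right-hand side, and add $(\psi(0)-\psi_0(0),\dd_1\psi(0))$ to $\mu$.

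\begin{lemma}\label{deg}
The fixed point $(\psi_0,0)$ is isolated and has odd index.
\end{lemma}

\begin{proof}
Put $\psi=\psi_0+v$ and deform the map linearly into its odd part with respect to $(v,\mu)$. By Borsuk's theorem it suffices to exclude a sequence of nonzero fixed points of the deformed maps tending to $0$. Normalise such a sequence by $\|v\|_{L^2}+|\mu|=1$. It satisfies
$$\Delta v=K_nv+(\mu_0+\mu_1y_1)\kappa_n,$$
where $\kappa_n\to\kappa(\psi_0)$ and $K_n$ is an average of difference quotients of $F$. We have $K_n\ge-C$. Moreover, $K_n\to F'(\psi_0)$ locally uniformly in $B_1$, and $K_n\to+\infty$ uniformly outside $B_1$. The integrals $\int|\nabla v|^2+K_nv^2$ are bounded. So a subsequence converges to a nonzero pair $(v,\mu)$, with $v\in H_0^1(B_1)$ and $v(0)=\dd_1v(0)=0$. In the variable $\varrho=|y|$, the cosine coefficients of $v$ satisfy
$$\varrho^{-1}(\varrho v_j')'=(F'(\psi_0)+j^2\varrho^{-2})v_j+\mu_j\varrho^j\kappa(\psi_0),$$
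with $\mu_j=0$ for $j\ge2$.

For $j=0,1$ the function $v_j$ vanishes up to the support of $\kappa(\psi_0)$. From there on $F'(\psi_0)>0$, so if $\mu_j\ne0$ then $|v_j|$ increases, which contradicts $v_j(1)=0$. Hence $\mu_j=0$ and $v_j=0$. The homogeneous equation with $j=1$ has the positive solution $-\psi_0'$, so its quadratic form is nonnegative. For $j\ge2$ and $\chi\in C_0^\infty(0,1)$ this gives
$$(j^2-1)\int\chi^2v_j^2\,\varrho^{-1}d\varrho\le\int(\chi')^2v_j^2\,\varrho\,d\varrho.$$
By Hardy's inequality the right-hand side tends to zero along standard cutoffs $\chi\to1$. So $v_j=0$, a contradiction.
\end{proof}

\section{The spacetime}

We first describe a bearing at $\tau=0$. For a large $L$, put
$$w_0(r)=\Lambda\bar w(Lr)+\bar w(r/L),\qquad M=\tfrac23\rho_0\int w_0^2r^4dr=\tfrac23\rho_0\int w_0^2\,r\,dr.$$
The last equality defines $\Lambda$. We have $\Lambda^2\asymp L^7$ and $M\asymp L^5$. Since $\int w_0r^4dr=0$, the equation $\Delta_5a_0=-4\rho_0w_0$ has a radial solution which vanishes for $r\ge3L$ and is constant for $r\le1/L$. The constant is
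$$a_0(0)=\tfrac43\rho_0\int w_0\,r\,dr>0.$$

Choose $g_*\in C_0^\infty(2,3)$ with $\int g_*=M-\rho_0\int w_0^2r^2dr$, and let $V_1$ be the decaying solution of
$$\Delta_3V_1=-z^{-1}\dd_z(q_0+g_*)=-\tfrac13\rho_0\,r\,(w_0^2)'(1-P_2)-g_*'/r.$$
Its $P_2$ coefficient is $\frac13\rho_0r^{-3}\int_0^rw_0^2r^4dr$. Computing also the radial part, we find
$$V_1=-M\quad(r\le1/L),\qquad V_1=-\frac Mr+\frac{MP_2}{2r^3}\quad(r\ge3L).$$
Let $\cC$ be the circle $\varpi=1$, $z=0$, and let $G_\cC(x)$ be the mean of $1/|x-x'|$ over $x'\in\cC$. It equals $1+O(r^2)$ near the origin and $r^{-1}-\frac12P_2r^{-3}+O(r^{-5})$ near infinity. Put $V_0=V_1+MG_\cC$.

Let $V^{\rm in}$ and $V^{\rm out}$ be the solutions of \eqref{lim} which vanish for $r\le1/L$ and for $r\ge3L$. Then $V_0-V^{\rm in}$ is harmonic for $r<1$, and $V_0-V^{\rm out}$ is harmonic for $r>3$. By the formulas above,
\begin{equation}\label{mis}
|V_0-V^{\rm in}|\le CL^3\ \text{ on }\cD_{1/L},\qquad |V_0-V^{\rm out}|\le C\ \text{ on }\cD_L.
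\end{equation}
The discrepancies allowed by Lemma \ref{glue} are $\eta\Lambda^2L^{-2}\asymp L^5$ and $\eta L^2$. We fix $L\ge10$ so large that they exceed the bounds \eqref{mis} by at least $1$.

The term $MG_\cC$ is the potential of a deficit of mass along $\cC$. It will come from a light vortex ring with compact support.

\begin{lemma}\label{ring}
For all small $\tau$ the magnified system \eqref{EE} has a smooth stationary axisymmetric solution in $r<4L$, which is circular, with $\cA^I=0$, for $|r-1|\ge1/4$. Its $U,\Pi,\rho_1$ are bounded and $\cA^I\to0$ as $\tau\to0$. Every sequence $\tau\to0$ has a subsequence along which it tends on $\cD_{1/L}$ and $\cD_L$ to a limit $(V,a_0)$ with $|V-V_0|<1$.
\end{lemma}

\begin{proof}
\emph{The fluid in the ring.} Relabel the entropy so that $1/\rho=1/\rho_0+S$ when $p=p_0$. Put
$$\ln h(p,S)=\int_{p_0}^p\frac{dp'}{\mathsf e(p',S)+p'},\qquad n=\frac\rho h.$$
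The equations $\ddiv_gT=0$ and $u(S)=0$ follow from $\ddiv_g(nu)=0$, $u(S)=0$ and $i_ud(hu^\flat)=h_S\,dS$. Let $\cE$ and $S$ be functions of a stream function $\Psi$, and set
\begin{equation}\label{ber}
u^\flat=-\frac{\cE}{h}\vartheta^t-\frac{*d\Psi}{Wn},\qquad \cE=hN\Big(1+\frac{|\nabla\Psi|^2}{A^2W^2n^2}\Big)^{1/2}.
\end{equation}
The second formula says that $u$ is a unit vector; it will determine the pressure. Then $\ddiv_g(nu)=u(S)=0$, and \eqref{mix} holds with
$$\cF_\varphi=0,\qquad W\cF_t=-4\tau^4\int_0^\Psi\cE\,d\Psi.$$
The 1-form $i_ud(hu^\flat)-h_SdS$ is a multiple of $d\Psi$, and it vanishes if
\begin{equation}\label{GS}
\frac1{A^2Wn}\,\nabla\cdot\Big(\frac{h\nabla\Psi}{Wn}\Big)=\frac{\cE}{hN^2}\frac{d\cE}{d\Psi}-h_S\frac{dS}{d\Psi}+\frac{\cE\cF_t}{WnN^2}.
\end{equation}

Let $\varpi=1+\delta y_1$ and $z=\delta y_2$ with $y\in B_2$. The small number $\delta$ is fixed before $\tau$. Denote by $\hat F,\hat\kappa$ the primitives vanishing at $0$, define $c_1>0$ by $\rho_0c_1^2\int(\dd_2\psi_0)^2dy=2M$, and take
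$$\Psi=\tau^3\rho_0c_1\psi(y),\qquad S=\frac{\tau^2c_1^2\mu_1}{\rho_0\delta^3}\hat\kappa(\psi),$$
$$\ln\cE=\frac{\tau^6c_1^2}{\delta^2}\Big(\hat F(\psi)+\Big(\mu_0-\frac{\mu_1}{2\delta}\Big)\hat\kappa(\psi)\Big).$$
Since $\ln h=\tau^4(\rho_0^{-1}+S)\Pi+O(\tau^8)$, we can solve \eqref{ber} for $\Pi=-\rho_0r^2/2+O(\tau^2)$. Where $\psi\equiv0$ this gives $w=0$ and $\Pi=\cP^1_\tau(\Phi)$, with an analytic function $\cP^1_\tau(s)=-\rho_0s+O(\tau^4)$. The system \eqref{red} keeps the form \eqref{sys}, with $w=0$, with remainders depending also on $\mu,\psi,\nabla\psi$, and with
\begin{equation}\label{def}
\rho_1=-\rho_0c_1^2\delta^{-3}\mu_1\hat\kappa(\psi)+O(\tau^2).
\end{equation}
At $\tau=0$, the equation \eqref{GS} reduces to
\begin{equation}\label{GS0}
\frac1\varpi\nabla_y\cdot\frac{\nabla_y\psi}{\varpi}=F(\psi)+\big(\mu_0+\mu_1(y_1+\tfrac12\delta|y|^2)\big)\kappa(\psi).
\end{equation}
For small $\tau$, after multiplication by $\varpi^2$, it has the form
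\begin{equation}\label{qua}
a^{ij}\dd_i\dd_j\psi+b^i\dd_i\psi=K,\qquad a^{ij}=\delta^{ij}+O(\tau^2),\quad b^i=O(\delta)+O(\tau^2).
\end{equation}
The coefficients are smooth functions of $y,\mu,U,\nabla\psi$ and of finitely many expressions $H(\psi)$, and $b^i$ depends also on $\nabla U$. The term $K$ is a linear combination of the $H(\psi)$ with such coefficients. Each $H$ satisfies
\begin{equation}\label{sym}
|H^{(j)}(t)|\le C_{j,\epsilon}\,|t|^{1-j-\epsilon}\qquad(j\ge0,\ \epsilon>0).
\end{equation}
Moreover, $K/F(\psi)\ge3/4$ when $|\psi|$ is positive and less than a fixed constant.

\emph{The fluid outside the ring.} Put $\Omega(r^2/2)=w_0(r)$ and $\cP(r^2/2)=\cP^1_\tau(r^2/2)+\tau^2g_*(r)$. For $|r-1|>3/5$ we use \eqref{mod}. Near the edges of this region it gives $w=-\tau^4a$, whereas the ring needs $w=0$. So for $|r-1|<2/3$ we put $w=-\tau^4\chi(r)a$, where $\chi=0$ for $|r-1|\le1/4$ and $\chi=1$ for $|r-1|\ge1/2$.

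In this annulus $\alpha$ is close to $r\,dr$, and by symmetry its integral curves are closed. Let $s$ be constant on them and equal to $\Phi$ on the axis. Then $ds=\mathfrak j\,\alpha$, where $\mathfrak j=1$ on the axis and, along the curves,
$$\frac{d\ln\mathfrak j}{d\theta}=\frac{\dd_r\alpha_\theta-\dd_\theta\alpha_r}{\alpha_r}.$$
The right-hand side is $O(\tau^{10})$ and contains only first derivatives of $V,a,\beta$. So $s$ and $\mathfrak j$ are as regular as these derivatives. The functions $\Pi=\cP(s)$ and $\rho=-\mathfrak j\,\cP'(s)$ solve \eqref{eul}. They agree with \eqref{mod} for $|r-1|>3/5$, and with the fluid at $\psi\equiv0$ near the ring.

\emph{Existence.} On the circle $r=4L$ we impose
$$V=V_0,\qquad a=\beta=0,\qquad \im(Z\cH/W_Z)=0,\qquad \xi|_{\theta=0}=0.$$
The third condition expresses $\xi_\theta$ as an odd $\pi$-periodic function, built from $V,a,\beta$ and their derivatives of order at most two. So it gives Dirichlet data for $\xi$, which at $\tau=0$ depend only on $\beta$, linearly. We look for $V,a,\beta\in C^{2,1/4}$ and $\xi\in C^1$ in a large ball, and for $(\psi,\mu)$ in a small closed ball provided by Lemma \ref{deg}, with the normalisation \eqref{pla}. In the sources of \eqref{sys} we temporarily multiply $\psi$ by a cutoff supported in $B_2$ and equal to $1$ for $|y|\le7/4$.

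Freeze the coefficients $a^{ij}$, the lower order terms and the boundary data, and solve the resulting linear Dirichlet problems. The outputs are bounded in $C^{2,1/2}$ for $V,a,\beta$, in $C^{1,1/4}$ for $\xi$, and in every $W^{2,p}$ for $\psi$. This defines a compact map, continuous also in $\tau$. At $\tau=0$ its $(\psi,\mu)$ part does not depend on $U$, and its $U$ part is affine in $U$ with a nilpotent linear term. The degree is therefore that of \eqref{GS0}, which is odd for small $\delta$ by Lemma \ref{deg}. So there is a fixed point for all small $\tau$. As $\tau\to0$, fixed points converge along subsequences to those with $\tau=0$. As $\delta\to0$, the latter satisfy $(\psi,\mu)\to(\psi_0,0)$.

\emph{Support and smoothness.} Put $d=(3/2-|y|)_+$ and $\bar\psi=e^{-1/d}$. For $d\le d_0$, with a fixed small $d_0$, we have $a^{ij}\dd_i\dd_j\bar\psi+b^i\dd_i\bar\psi\le\frac12F(\bar\psi)$. Since $\psi$ is close to $\psi_0$, we have $|\psi|<\bar\psi$ at $d=d_0$, and the maximum principle gives $|\psi|\le\bar\psi$ for $d\le d_0$. Thus $\psi=0$ for $|y|\ge3/2$, and the cutoff is inactive. A negative minimum of $\psi$ is excluded by the sign of $K$.

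Smoothness follows by the argument of \cite[Theorem 2.1]{EF}. Let $\psi(y_0)=t>0$ be small. By \eqref{sym}, $\psi+t$ solves a linear equation with a zero order coefficient $O(t^{-\epsilon})$. Harnack's inequality \cite[Chapter 9]{GT} gives $\psi\le Ct$ in the disc of radius $t^{\epsilon/2}$ about $y_0$, whence $|\nabla\psi(y_0)|\le Ct^{1-\epsilon}$. Suppose that $\psi\in C^{j,1/2}$, and that $|\nabla^i\psi|\le C_\epsilon\psi^{1-\epsilon}$ for all $i\le j$ and $\epsilon>0$. Then each $H(\psi)$ is $C^j$ and obeys the same bounds. By \eqref{sys}, $U\in C^{j+1,1/2}_{\rm loc}$, so the coefficients of \eqref{qua} are $C^{j-1,1/2}$. Schauder's estimate in the same discs gives the hypothesis for $j+1$. Hence all the fields are smooth.

We recover $\cA^I=\cA^I_r\,dr$ from $\cF^I$ by integrating in $\theta$ from $\theta=0$. These forms are supported in $|r-1|\le2\delta$ and depend only on $r$ near the axis, so they are smooth in $\R^3$.

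\emph{The remaining equation.} By Lemma \ref{con}, $\cH$ is holomorphic in the disc $r<4L$. Since $W_Z$ is close to $-i/2$, there is a holomorphic function $f$ with $\im f=\arg W_Z$ on the boundary. Then $Z\cH e^{-f}$ is real on the boundary and vanishes at the origin, so $\cH=0$. We have $\zeta=\ln b$ at the pole of the boundary, hence on the whole axis.

\emph{The limit.} Multiply \eqref{GS0} by $\dd_1\psi$ and integrate by parts. This gives
$$\mu_1\int\varpi\,\hat\kappa(\psi)\,dy=\delta\int\varpi^{-3}(\dd_2\psi)^2dy.$$
By \eqref{def} and the choice of $c_1$, at $\tau=0$ the source $\rho_1$ in the ring is nonpositive, and its integral over $\R^3$ tends to $-4\pi M$ as $\delta\to0$. So it converges weakly to $M\Delta_3G_\cC$. The function $V-V_0$ is harmonic away from the ring and vanishes at $r=4L$. It therefore tends to zero locally uniformly off $\cC$, and hence on $\cD_{1/L}$ and $\cD_L$. It remains to fix $\delta$ and apply Lemma \ref{hopf}.
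\end{proof}

We can now assemble a bearing. Take the first solution of Lemma \ref{start} for the profile $\Lambda\bar w(Lr)$ and add $a_0(0)$ to $a$. This is only a passage to rotating coordinates. Take the second solution of Lemma \ref{start} for the profile $\bar w(r/L)$. By \eqref{mis} and Lemma \ref{glue}, the first can be joined to the solution of Lemma \ref{ring} near $r=2/L$, and the latter to the second near $r=2L$. This works along a subsequence of any sequence $\tau\to0$, hence for all small $\tau$. The conformal changes are close to the identity, and we interpolate them by cutoffs to obtain global coordinates.

Return to the original units. For every small $\tau$ we have a stationary axisymmetric solution of \eqref{EE} which is the star for $|x|\ge3L\tau^2$. For $|x|\le\tau^2/L$ it is again the star, in coordinates rotating with the angular velocity
$$a_0(0)\,\tau^5.$$
Its $e$, $p$ and metric coefficients tend uniformly to those of the star as $\tau\to0$.

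\begin{lemma}\label{kil}
In a spherical shell slightly larger than a bearing, every Killing field is a linear combination of $\dd_t$ and $\dd_\varphi$.
\end{lemma}

\begin{proof}
A Killing field preserves $e$ and $p$. In the static outer part of the shell $dp\ne0$, so the field is tangent to the cylinders $r=\text{const}$ and commutes with their unit normal. Hence the Killing algebra embeds into $\R\dd_t\oplus\mathfrak{so}(3)$. Since $\mathfrak{so}(3)$ has no two-dimensional subalgebra, it is either the span of $\dd_t,\dd_\varphi$ or everything. In the latter case, for the same reason, its orbits off the axis have dimension at least three, so $\rho$ is constant on the isobaric sheets. This contradicts \eqref{mod} on the outer sheets where $w\,\Omega'\ne0$, because $X$ vanishes only on the axis.
\end{proof}

Let $\omega_1,\dots,\omega_k$ be as in the Theorem, and choose $\omega_{k+1}\in(0,c\,\omega_k)$. Define $\tau_j$ by $a_0(0)\tau_j^5=\omega_j$. If $c$ is small, the corresponding bearings exist and occupy disjoint shells in $|x|<\varepsilon$. Let $R_j(\vartheta)$ be the rotation by $\vartheta$ about the $z$ axis for odd $j$, and about a perpendicular axis for even $j$. Put
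$$x_0=x,\qquad x_j=R_j(-\omega_jt)\,x_{j-1}.$$
For $j=1,\dots,k+1$ in turn, insert the $j$th bearing, with the axis of $R_j$, in the coordinates $(t,x_{j-1})$. This is possible because inside the previous bearing the solution is exactly the star in these coordinates. The result solves \eqref{EE} and has properties (1) and (2).

Let $T_j$ be the field $\dd_t$ at fixed $x_j$, and let $Y_j$ be the rotation field of the $j$th bearing, so that $T_j=T_{j-1}+\omega_jY_j$. By Lemma \ref{kil}, in the gap between the bearings $j$ and $j+1$ a Killing field lies in the span of $T_j,Y_j$ and in that of $T_j,Y_{j+1}$. The two axes differ, so it is a multiple of $T_j$. For $k=1$ this leaves $T_1=\dd_t+\omega_1\dd_\varphi$, which is a Killing field everywhere but is not timelike near infinity. For $k\ge2$, in the second bearing the field is a multiple both of $T_1$ and of $T_2$, so it is zero. The Theorem is proved.

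\begin{remark}
For an ideal gas the whole spacetime can be made smooth. Take for $e$ a small multiple of a smooth nonincreasing function of the area radius, with compact support and constant near the centre. Integrate the Tolman--Oppenheimer--Volkoff equation inwards from $p=0$. Then $0<p\ll e$ in the fluid, and the ideal gas law defines $S$. Near the centre this is Schwarzschild's interior solution, which is analytic. The resulting periodic metrics are $C^\infty$ on $\R^4$ and satisfy the dominant energy condition, and the speed of sound is less than that of light.
\end{remark}

\section{Flows invisible from outside}

There is no conflict with \cite{AS}, since our spacetimes are static outside a small ball. The Theorem shows that the Killing field found near infinity need not extend through the matter. The case $k=1$ also shows that a fluid with helical symmetry, and with no axial symmetry, can be asymptotically flat.

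The turning of the inner region is the dragging of inertial frames by a rotating shell. It is known from the work of Thirring and of Brill and Cohen \cite{BC}, and it was studied to second order in the rotation by Pfister and Braun \cite{PB}. It has no Newtonian counterpart. What we needed is a shell which drags the frames and produces exactly no other field on either side.

At the order of our limit problem, circular flows alone cannot do this. If $q$ has compact support, then \eqref{pre} and an integration by parts give
$$\int_{\R^3}\rho_1\,(2z^2-\varpi^2)\,dx=-\rho_0\int_{\R^3}w^2\varpi^2\,dx,$$
so any rotation creates a quadrupole moment of one sign. The ring cancels it. (The deformation of relativistic stars by meridional circulation was studied numerically in \cite{BSM}.) Our choice of $M$ and $c_1$ means that, to leading order,
$$\int_{\R^3}(2u_z^2-u_\varpi^2-u_\varphi^2)\,dx=0$$
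for the orthonormal components of the velocity. Every steady Euler flow with compact support, Gavrilov's in particular, satisfies this identity.

The variation of the entropy is essential for the method, because it is what makes $q$ a free function. We do not know whether there are periodic stars with a barotropic equation of state, and we make no claim about stability.

\end{document}
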